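# The Borcherds Form Φ₁₂ as the Discriminant of a Singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Milnor lattice of $x_1^5+x_2^5+x_3^5+x_1x_2x_3+x_4^3+x_5^2$ is the even unimodular lattice of signature $(26,2)$. We construct a period map from the deformation space of this singularity to the corresponding 26-dimensional symmetric domain. We prove that it is a local isomorphism off the discriminant, and that the discriminant is the pullback of the square of the denominator function of the fake monster Lie algebra. Restricting to the deformations of the cusp singularity $T_{5,5,5}$ gives a period map to the 13-dimensional ball quotient of Allcock's monstrous proposal.

## 1 Introduction

Let $f$ be a simple singularity. Period integrals identify its Milnor lattice with a root lattice, and Milanov–Zha [17] computed the image of this lattice explicitly. In the coordinates given by the periods, the discriminant of $f$ is the square of the product of the positive roots. Looijenga [14, 15] found that the discriminants of simple elliptic and cusp singularities are governed in a similar way by infinite root systems. K. Saito's program of primitive automorphic forms [18] asks how the picture continues, and Gritsenko–Nikulin [12] proposed that discriminants of families of K3 surfaces should be related to denominator functions of Lorentzian Kac–Moody algebras.

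The basic example of such a function is Borcherds' form $\Phi_{12}$ [6], which lives on a domain of dimension 26. It has entered geometry through its quasi-pullbacks to moduli spaces of K3 surfaces [7], whose dimension is at most 19. We are not aware of an earlier period map onto an open subset of the whole domain. The same is true of the 13-dimensional ball inside it which Allcock [1] related to the monster group. In this paper we obtain both from one hypersurface singularity, and we identify $\Phi_{12}^2$ with its discriminant.

### 1.1 The singularity and its periods

Put
$$g=x_1^5+x_2^5+x_3^5+x_1x_2x_3,\qquad f=g+x_4^3+x_4^6+x_5^2 .$$
The germ of $g$ at $0$ is the cusp singularity $T_{5,5,5}$. The term $x_4^6$ can be removed by a local change of the coordinate $x_4$. We keep it because it gives a convenient compactification.

Let $\mathcal B$ be the set of the 26 monomials
$$x_4^k,\qquad x_i^jx_4^k\qquad(1\le i\le3,\ \ 1\le j\le4,\ \ k=0,1).$$
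Together with $x_1x_2x_3$ and $x_1x_2x_3x_4$, they form a basis of the local Milnor ring $H_f$, so $\mu=28$. We have $f=\frac25x_1x_2x_3$ in $H_f$. Hence
$$F(x,s)=f(x)+\sum_{\phi\in\mathcal B}s_\phi\,\phi(x)$$
defines a miniversal deformation of the hypersurface germ $\{f=0\}$.

The parameter $s$ varies in a small ball $S\subset\mathbb C^{26}$, which we shrink whenever necessary. Let $V_s$ be the intersection of $\{F(\cdot,s)=0\}$ with a Milnor ball. Let $\Delta$ be a reduced equation of the discriminant, and put $S'=\{\Delta\ne0\}$. We write $\lambda=-s_1$. On the *$\lambda$-axis*, where the other parameters vanish, $F=f-\lambda$.

Fix a reference point on the positive $\lambda$-axis. Let $\Lambda=H_4(V_s;\mathbb Z)$ be the Milnor lattice there, with intersection pairing $(\ |\ )$. A *root* is a vector $r\in\Lambda$ with $(r|r)=2$. Vanishing cycles are roots. The pairing turns out to be unimodular, and we use it to identify $H^4(V_s;\mathbb C)$ with $\Lambda_{\mathbb C}$.

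Put $\omega=dx_1\wedge\dots\wedge dx_5$. For a polynomial $\phi(x)$, the classes
$$I_\phi(s)=\Big[\frac{\phi\,\omega}{dF}\Big],\qquad P_\phi(s)=\partial_\lambda I_\phi(s)=\Big[\operatorname{Res}\frac{\phi\,\omega}{F^2}\Big]$$
are multivalued holomorphic functions $S'\to\Lambda_{\mathbb C}$.

### 1.2 Automorphic interpretation of the discriminant

Suppose that $\Lambda$ is even and unimodular of signature $(26,2)$. Let $\mathcal D^\bullet$ be one of the two components of
$$\{v\in\Lambda_{\mathbb C}\mid (v|v)=0,\ (v|\bar v)<0\}.$$
Put $\mathcal D=\mathcal D^\bullet/\mathbb C^*$, and let $O^+(\Lambda)$ be the group of isometries preserving $\mathcal D^\bullet$.

Borcherds [6] constructed a holomorphic function $\Phi=\Phi_{12}$ on $\mathcal D^\bullet$ which is homogeneous of degree $-12$ and satisfies $\Phi(\gamma v)=\det(\gamma)\Phi(v)$ for $\gamma\in O^+(\Lambda)$. It vanishes exactly on the hyperplanes orthogonal to the roots. Its product expansion is the denominator formula of the fake monster Lie algebra.

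**Theorem 1.1.**

*(a) The Milnor lattice $\Lambda$ is even and unimodular of signature $(26,2)$. The monodromy group is $O^+(\Lambda)$.*

*(b) There is a holomorphic function $c$ on $S$ with $c(0)=0$ such that*
$$P(s):=P_1(s)+c(s)P_{x_4}(s)$$
*takes values in one component $\mathcal D^\bullet$. The multivalued map $[P]\colon S'\to\mathcal D$ is a local isomorphism.*

*(c) There is a nowhere vanishing holomorphic function $u$ on $S$ such that*
$$\Phi_{12}\big(P(s)\big)^2=u(s)\,\Delta(s).$$

*(d) Suppose that $V_s$ has only simple singularities. Then the branches of $P$ extend continuously to $s$. The roots orthogonal to $P(s)$ form a root system whose Dynkin type is the singularity type of $V_s$. If $W_s$ is its Weyl group, then $[P]$ identifies a neighborhood of $s$ with an open subset of $\mathcal D/W_s$.*

Let $\varepsilon=e^{2\pi\mathbf i/3}$ and $\mathcal E=\mathbb Z[\varepsilon]$. The symmetry $x_4\mapsto\varepsilon x_4$ turns $\Lambda$ into a Hermitian $\mathcal E$-lattice $L$. Let $S_0\subset S$ be the subspace on which the coefficients of the monomials divisible by $x_4$ vanish. It is the base of a miniversal deformation of the surface singularity $\{g=0\}$. Let $\Delta_0$ be a reduced equation of the discriminant of that deformation.

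**Theorem 1.2.** *The lattice $L$ is the lattice of signature $(13,1)$ in Allcock's proposal [1], and the monodromy group over $S_0\cap S'$ is its full isometry group. On $S_0$ we have $P=P_1$. The map $[P]$ is a local isomorphism from $S_0\cap S'$ to the complex ball of $L$, and*
$$\Phi_{12}(P(s))=u_0(s)\,\Delta_0(s)$$
*for a nowhere vanishing holomorphic function $u_0$ on $S_0$.*

Both theorems concern a neighborhood of $s=0$. We do not claim that the period maps are injective or surjective, so they do not exhibit the whole arithmetic quotients as moduli spaces.

The method is to reduce each assertion to a computation along the $\lambda$-axis, by extending a holomorphic or plurisubharmonic function across the discriminant. Along the axis we need to know the position of the Milnor lattice relative to the leading terms of the periods, which is the question studied in [17] for simple singularities. The use of a cyclic triple cover to produce an Eisenstein lattice comes from Allcock–Carlson–Toledo [3]. Comparing the weight of a Borcherds form with its zeros in a family is the idea of [7].

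## 2 The Milnor lattice

### 2.1 The Seifert form

We recall some facts from [4, Chapter 2]. Stabilize a singularity so that its vanishing cycles have self-intersection $2$. Let $\chi$ be the bilinear form which is upper unitriangular in a distinguished basis and whose symmetrization $\chi+\chi^T$ is the intersection pairing. Up to conventions this is the Seifert form. The operator $C$ defined by $\chi(y,x)=-\chi(x,Cy)$ is the classical monodromy or its inverse. For a sum of two singularities in separate variables, the lattice and $\chi$ are tensor products, and therefore $C=-C_1\otimes C_2$.

Gabrielov's Dynkin diagram for $T_{5,5,5}$ [9] can be expressed as follows. The Milnor lattice $H$ of $g$ is generated by $a$, $d$, and $e_{ij}$ ($1\le i\le3$, $j\in\mathbb Z/5$), subject to the relations $\sum_je_{ij}=d$. The form is
$$\chi(a,a)=1,\qquad\chi(a,e_{ij})=\delta_{j,0},\qquad\chi(e_{ij},a)=-\delta_{j,1},$$
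$$\chi(e_{ij},e_{i'j'})=\delta_{i,i'}(\delta_{j,j'}-\delta_{j-1,j'}).$$
The distinguished basis consists of the three chains $e_{i4},e_{i3},e_{i2},e_{i1}$, followed by $a$ and $a+d$.

Denote the operator $C$ of $g$ by $t$. A direct check gives
$$t\,e_{ij}=e_{i,j-1},\qquad t\,a=a+d-e_{10}-e_{20}-e_{30},\qquad t^5a=a+2d.\tag{2.1}$$

Put $\kappa=1-\varepsilon$. We identify the Milnor lattice of $x_4^3$ with $\mathcal E$, with distinguished basis $(1,\varepsilon)$. Its form is $\chi(\alpha,\beta)=\frac23\operatorname{Re}(\kappa\alpha\bar\beta)$, and its operator $C$ is multiplication by $\varepsilon$. Consequently
$$\Lambda=H\otimes\mathcal E,\qquad(\ |\ )=\tfrac23\operatorname{Re}\langle\ ,\ \rangle,$$
where the Hermitian form, linear in the first argument, is determined by
$$\langle x,y\rangle=\kappa\,\chi(x,y)+\bar\kappa\,\chi(y,x),\qquad x,y\in H.\tag{2.2}$$
This is the Hermitian lattice $L$. The symmetry $x_4\mapsto\varepsilon x_4$ acts on it by $\varepsilon^{\pm1}$.

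Let $\sigma$ be the operator by which the period vectors on the $\lambda$-axis change when $\lambda$ goes once around $0$. Then $\sigma=(-\varepsilon t)^{\pm1}$.

### 2.2 The isotropic plane

Put $K_i=\bigoplus_{j=1}^4\mathcal Ee_{ij}$, $K=K_1\oplus K_2\oplus K_3$, and $J=\mathcal Ed$.

Each $K_i$ is the Milnor lattice of $x^5+y^3$, that is, $E_8$. The $K_i$ are mutually orthogonal, and $J$ is isotropic and orthogonal to $K$. Since $\langle d,a\rangle=\varepsilon-\bar\varepsilon$, the pairing between $J$ and $\Lambda/(K\oplus J)=\mathcal Ea$ is perfect. It follows that $J^\perp=K\oplus J$ and
$$\Lambda=K\oplus\langle w_1,w_1^*\rangle\oplus\langle w_2,w_2^*\rangle.\tag{2.3}$$
Here $w_1,w_2$ is a basis of $J$, and each pair $w_i,w_i^*$ consists of isotropic vectors with $(w_i|w_i^*)=1$. Thus $\Lambda$ is even and unimodular of signature $(26,2)$.

By Ebeling's theorem [8], the monodromy group of a singularity that is not of type $T_{p,q,r}$ consists of the isometries of real spinor norm $1$ acting trivially on $\Lambda^*/\Lambda$. In our case this group is $O^+(\Lambda)$. This proves Theorem 1.1(a).

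Let $\Lambda_\alpha\subset\Lambda_{\mathbb C}$ be the generalized eigenspace of $\sigma$ for the eigenvalue $e^{2\pi\mathbf i\alpha}$. It is paired perfectly with $\Lambda_{-\alpha}$. By (2.1), each primitive 30th root of unity has multiplicity 3, and each primitive 6th root of unity has multiplicity 2.

Write the unipotent part of $\sigma$ as $e^{2\pi\mathbf iN}$ with $N$ nilpotent. Let $N_0$ be the $\mathcal E$-linear map which sends $a$ to $d$ and kills $J^\perp$. Then $\sigma^{30}=1\pm12N_0$. In particular $N_0$ is skew-symmetric, and its image is exactly $J$. Hence, for some choice of sign,
$$Nv=\pm\frac1{2\pi\mathbf i}\cdot\frac25\,\big((v|w_1)w_2-(v|w_2)w_1\big).\tag{2.4}$$
The operator $N$ vanishes on the eigenspaces of order 30.

**Lemma 2.1.** *Let $b\in\Lambda_{5/6}$ satisfy $Nb\ne0$. Then $(b|\cdot)$ is injective on $J_{\mathbb R}$, and no root contained in $J^\perp$ is orthogonal to $b$.*

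*Proof.* By (2.4), the functional $(b|\cdot)$ is nonzero on $J$. Since $b$ is an eigenvector of $\sigma$ modulo $J_{\mathbb C}$, its kernel in $J_{\mathbb R}$ is $\sigma$-invariant. But $\sigma$ acts on this plane as a rotation of order 6, so the kernel is zero.

Let $r\in J^\perp$ be a root. Its image in $K$ is a root, so $r\in K_i\oplus J$ for some $i$. This lattice has $\mathcal E$-basis $e_{i0},\dots,e_{i4}$, which $t$ permutes cyclically.

The vector $b$ lies in the generalized $1$-eigenspace of the isometry $t$. It is therefore orthogonal to $(1-t)(K_i\oplus J)$. Suppose that $(b|r)=0$. Then $r+tr+\dots+t^4r$ belongs to $J$ and is orthogonal to $b$, so it vanishes. Hence $r=(1-t)r'$ with $r'\in K_i\oplus J$ and $r'\notin J$.

On $(K_i\oplus J)/J\cong E_8$, the eigenvalues of $t$ are primitive 5th roots of unity. We obtain
$$2=(r|r)\ \ge\ \big|1-e^{2\pi\mathbf i/5}\big|^2\,(r'|r')>2,$$
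a contradiction. ∎

## 3 The period map

### 3.1 Behavior along the discriminant

We use the following standard properties of a miniversal deformation (see [16]). The discriminant is irreducible, and its smooth points correspond to the fibers whose only singularity is one node. Its equation vanishes to order $\mu$ along the $\lambda$-axis. In our case,
$$\Delta|_{\lambda\text{-axis}}=\lambda^{28}\cdot(\text{unit}).\tag{3.1}$$

Near a smooth point of the discriminant, let $\delta$ be the vanishing cycle. The Picard–Lefschetz formula and the Morse lemma give $I_\phi=A+\Delta^{3/2}B\,\delta$, where $A$ and $B$ are holomorphic and $A$ takes values in $\delta^\perp$ (see [4, Chapters 10 and 12]). Differentiating, we get expressions of the same kind:
$$P_\phi=A'+\Delta^{1/2}B'\delta,\qquad \frac{\partial P_\phi}{\partial s_\psi}=A''+\Delta^{-1/2}B''\delta.\tag{3.2}$$

The functions $(P_\phi|P_\psi)$ and $(P_\phi|\partial_\lambda P_\psi)$ are single-valued on $S'$. By (3.2) they are holomorphic at the smooth points of the discriminant. By Hartogs' theorem they are holomorphic on $S$.

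### 3.2 Asymptotics along the axis

For a holomorphic 5-form $\eta$ there is a convergent expansion
$$\Big[\frac{\eta}{df}\Big]=\lambda^N\sum_{\alpha>0}\lambda^{\alpha-1}A_\alpha(\eta),\qquad A_\alpha(\eta)\in\Lambda_\alpha .$$
The *order* of $\eta$ is the least $\alpha$ with $A_\alpha(\eta)\ne0$. Orders induce a decreasing filtration on $H_f=\Omega^5/df\wedge\Omega^4$. Its jumps, counted with multiplicity, form the spectrum of $f$. The spectrum is symmetric about $5/2$, so its sum is $70$ (see [4, Chapter 13] and [20]).

The germ $f$ is convenient, and it is Newton non-degenerate because the exponents on each compact face are linearly independent. Hence the order of a monomial form is at least its Newton order [19]. The Newton orders of the forms $\phi\,\omega$, for $\phi$ in our basis of $H_f$, are
$$\beta(x_i^jx_4^k)=\frac{11}6+\frac j5+\frac k3\quad(0\le j\le4),\qquad\beta(x_1x_2x_3x_4^k)=\frac{17}6+\frac k3 .$$
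These 28 numbers also have sum $70$. Therefore the monomials, placed in the degrees $\beta(\phi)$, form a basis of the associated graded space of $H_f$.

Put $a_\phi=A_{\beta(\phi)}(\phi\,\omega)$.

**Lemma 3.1.** *The vectors $a_\phi$ $(\phi\in\mathcal B)$, $Na_1$, and $Na_{x_4}$ form a basis of $\Lambda_{\mathbb C}$.*

*Proof.* By the preceding paragraph, the vectors $a_\phi$ with a given value of $\beta(\phi)$ are linearly independent. Distinct values of $\beta$ on $\mathcal B$ are distinct modulo $\mathbb Z$. It remains to show that $Na_\phi\ne0$ for $\phi=1$ and $\phi=x_4$.

Suppose that $Na_\phi=0$. Put $\beta=\beta(\phi)$ and write $\phi\,\omega=d\xi$. The form $f\phi\,\omega$ has period vector $\lambda I_\phi$, with leading term $\lambda^\beta a_\phi$. The form $df\wedge\xi$ has period vector $\int_0^\lambda I_\phi\,d\lambda$, with leading term $\lambda^\beta a_\phi/\beta$. Thus $f\phi\,\omega-\beta\,df\wedge\xi$ has order greater than $\beta+1$. Its class in $H_f$ is $\frac25x_1x_2x_3\phi$, which is nonzero in the graded piece of degree $\beta+1$. This is a contradiction. ∎

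Put $b_\phi=(\beta-1+N)a_\phi$, where $\beta=\beta(\phi)$. On the $\lambda$-axis,
$$P_\phi=\lambda^N\big(\lambda^{\beta-2}b_\phi+\cdots\big),\qquad\partial_\lambda P_\phi=\lambda^N\big(\lambda^{\beta-3}(\beta-2+N)b_\phi+\cdots\big),\tag{3.3}$$
where the dots denote higher powers of $\lambda$. No $\beta(\phi)$ is an integer. Lemma 3.1 therefore shows that $Nb_1\ne0$, that $Nb_{x_4}\ne0$, and that the vectors
$$b_1,\qquad b_{x_4},\qquad(\beta(\phi)-2+N)b_\phi\quad(\phi\in\mathcal B)\tag{3.4}$$
form a basis of $\Lambda_{\mathbb C}$.

### 3.3 The isotropic period vector

**Lemma 3.2.** *There is a unique holomorphic germ $c$ with $c(0)=0$ such that $P=P_1+cP_{x_4}$ satisfies $(P|P)=0$. It vanishes on $S_0$. Moreover, $(P|P_{x_4})$ does not vanish at $s=0$.*

*Proof.* The operator $\lambda^N$ is an isometry. By (3.3), on the axis we have
$$(P_1|P_{x_4})=(b_1|b_{x_4})+o(1),$$
$$(P_1|\partial_\lambda P_{x_4})=\lambda^{-1}\big(b_1\,\big|\,(\tfrac16+N)b_{x_4}\big)+o(\lambda^{-1}).$$
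The second function is holomorphic at $0$, so $(b_1|b_{x_4})=-6(b_1|Nb_{x_4})$.

The nonzero vector $Nb_{x_4}\in\Lambda_{1/6}$ is orthogonal to $Nb_1$, because $J$ is isotropic. Since $b_1$ and $Nb_1$ span $\Lambda_{5/6}$, it cannot also be orthogonal to $b_1$. Hence $(P_1|P_{x_4})(0)\neq0$.

For $s\in S_0$, the symmetry $x_4\mapsto\varepsilon x_4$ preserves $V_s$ and multiplies $P_1(s)$ by $\varepsilon$. Thus $(P_1|P_1)=0$ on $S_0$. The lemma now follows by applying the implicit function theorem to
$$(P_1|P_1)+2c\,(P_1|P_{x_4})+c^2(P_{x_4}|P_{x_4})=0.\qquad∎$$

Consider the following determinant, computed in an integral basis of $\Lambda$:
$$D=\det\Big(P,\ P_{x_4},\ \frac{\partial P}{\partial s_\phi}\ (\phi\in\mathcal B)\Big).$$

**Proposition 3.3.** *The function $\Delta D^2$ extends to a nowhere vanishing holomorphic function on $S$.*

*Proof.* The function $D^2$ is single-valued. By (3.2), $\Delta D^2$ is holomorphic at the smooth points of the discriminant, and hence on $S$. It is enough to show that its value at $0$ is nonzero.

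We have $\partial P_1/\partial s_\phi=-\partial_\lambda P_\phi$, and $c=0$ on the axis. The terms containing derivatives of $c$ are multiples of the column $P_{x_4}$. So on the axis
$$D=\pm\det\big(P_1,\ P_{x_4},\ \partial_\lambda P_\phi\ (\phi\in\mathcal B)\big).$$
The leading coefficients of these columns are the basis (3.4), and $\det\lambda^N=1$. The leading exponents are the numbers $\beta-3$ for the 28 basis monomials of $H_f$. Their sum is $70-84=-14$. Thus $D$ is asymptotic to a nonzero multiple of $\lambda^{-14}$, and the claim follows from (3.1). ∎

In particular, $[P]$ is an immersion of $S'$ into the quadric $\{(v|v)=0\}\subset\mathbb P(\Lambda_{\mathbb C})$. Both have dimension 26, so it is a local isomorphism.

### 3.4 The Hodge–Riemann inequality

The fibers $V_s$ are not compact, so the remaining part of Theorem 1.1(b) needs an argument.

**Proposition 3.4.** *We have $(P|\bar P)\to-\infty$ as $s\to0$ in $S'$.*

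*Proof.* *Step 1: compactification.* Give $x_1,\dots,x_5$ the weights $6,6,6,5,15$. The part of $F$ of top degree is $x_1^5+x_2^5+x_3^5+x_4^6+x_5^2$, of degree 30. Homogenizing with a variable $x_0$ of weight 1 gives hypersurfaces
$$Y_s\subset\mathbb P(1,6,6,6,5,15),$$
which are quasi-smooth along $x_0=0$.

At a critical point of $g$ we have $5x_i^5=-p$ for $i=1,2,3$, where $p=x_1x_2x_3$. Away from the origin this forces $p^2=-1/125$, and the critical value $2p/5$ is not real. The critical values of $x_4^3+x_4^6$ are $0$, attained only at $x_4=0$, and $-1/4$. Hence the origin is the only point where $Y_0$ is not quasi-smooth, and $Y_s$ is quasi-smooth for $s\in S'$.

The primitive cohomology groups $\mathcal H_s\subset H^4(Y_s;\mathbb C)$ form a polarized variation of Hodge structure over $S'$. By [22], the Hodge subspace $\mathcal F^{4-k}$ is spanned by residues of forms with a pole of order $k+1$ and a numerator of degree $30(k+1)-39$. Therefore $\mathcal F^4=0$.

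The numerator $x_0^{21}+c(s)x_0^{16}x_4$ defines a class $v(s)\in\mathcal F^3=\mathcal H^{3,1}$ whose restriction to $V_s$ is $P(s)$. The Hodge–Riemann relations give $(v|\bar v)=-\|v\|^2$, where $\|\cdot\|$ is the Hodge norm.

*Step 2: the orthogonal complement.* The inclusion $V_s\subset Y_s$ embeds $\Lambda_{\mathbb C}$ isometrically in $\mathcal H_s$. Restriction to $V_s$ is the orthogonal projection onto this subspace. Write $v=P+v^\perp$.

A class orthogonal to $\Lambda$ is represented by a cycle in $Y_s\setminus V_s$. These spaces form a locally trivial fibration over the whole of $S$. The period of $v$ over such a cycle is the integral of a meromorphic form over a tube, which can be kept fixed as $s$ varies slightly. Hence $v^\perp$ is a holomorphic function on $S$ with values in a fixed vector space, and
$$(P|\bar P)=-\|v\|^2+O(1).\tag{3.5}$$

*Step 3: a plurisubharmonic function.* Regard $P_{x_4}$ as a holomorphic section of $\mathcal H$ over $S'$. Let $\psi(s)$ be the squared Hodge norm of its image in $\mathcal H/\mathcal F^2=\mathcal H^{1,3}$. This bundle is dual to the smallest nonzero Hodge bundle $\mathcal F^3$, so it has seminegative curvature [11]. Therefore $\psi$ is plurisubharmonic on $S'$.

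Near a smooth point of the discriminant, the monodromy of $\mathcal H$ has order 2. The variation of Hodge structure then extends over the double cover [11, 21]. By (3.2), $\psi$ is bounded there.

A plurisubharmonic function extends across a hypersurface near which it is bounded above, and across any analytic set of codimension at least 2 [10]. So $\psi$ extends to a plurisubharmonic function on $S$.

On the $\lambda$-axis, the Hodge norms of flat sections grow at most like a power of $|\log|\lambda||$ in each sector [21]. By (3.3), the flat coordinates of $P_{x_4}$ are $O(|\lambda|^{1/6}|\log|\lambda||)$. Hence $\psi\to0$ along the axis. The mean value inequality on the axis gives $\psi(0)\le0$. Upper semicontinuity then gives $\psi(s)\to0$ as $s\to0$ in $S'$.

*Step 4: conclusion.* Since $v$ has type $(3,1)$,
$$|(P|P_{x_4})|=|(v|P_{x_4})|\le\|v\|\,\psi^{1/2}.$$
The left side is bounded away from zero by Lemma 3.2. Thus $\|v\|\to\infty$, and (3.5) finishes the proof. ∎

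We shrink $S$ so that $(P|\bar P)\le-1$ on $S'$. The universal cover of $S'$ is connected, so $P$ takes values in one component $\mathcal D^\bullet$. This completes the proof of Theorem 1.1(b).

## 4 The discriminant

### 4.1 The leading Fourier–Jacobi coefficient

Using (2.3), write a vector $v\in\mathcal D^\bullet$ in the form
$$\frac v{(v|w_1)}=w_1^*+\tau w_2^*+z-\rho\,w_2+\big(\tau\rho-\tfrac12(z|z)\big)w_1,\qquad z\in K_{\mathbb C}.$$
The inequality $(v|\bar v)<0$ becomes $2\operatorname{Im}\tau\operatorname{Im}\rho>(\operatorname{Im}z|\operatorname{Im}z)$. After changing the signs of $w_2$ and $w_2^*$ if necessary, $\tau$ and $\rho$ lie in the upper half-plane.

At the boundary component corresponding to a Niemeier lattice with roots, $\Phi$ vanishes to order equal to the Coxeter number, and its leading coefficient is the affine Weyl denominator. This consequence of Borcherds' product formula is stated by Gritsenko in [13]. For $K=E_8^{\oplus3}$ it reads
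$$\Phi(v)=(v|w_1)^{-12}\sum_{m\ge30}\varphi_m(\tau,z)\,e^{2\pi\mathbf im\rho},\tag{4.1}$$
where, up to a nonzero constant,
$$\varphi_{30}(\tau,z)=\eta(\tau)^{24}\prod_{r>0}\frac{\vartheta(\tau,(r|z))}{\eta(\tau)} .$$
The product is over the positive roots of $K$. Here $\eta$ is the Dedekind eta function and $\vartheta$ is the odd Jacobi theta function. Thus $\varphi_{30}(\tau,z)=0$ if and only if $(r|z)\in\mathbb Z+\mathbb Z\tau$ for some root $r\in K$.

### 4.2 Proof of Theorem 1.1(c)

The function $\Phi(P)^2$ is single-valued on $S'$. Consider a smooth point of the discriminant. By (3.2), $P$ extends holomorphically to the double cover on which $\Delta^{1/2}$ is a coordinate. Since $(P|\bar P)\le-1$, the extension takes values in $\mathcal D^\bullet$. It maps the ramification divisor into $\delta^\perp$, where $\Phi$ vanishes.

Therefore $u=\Phi(P)^2/\Delta$ is holomorphic at the smooth points of the discriminant, and hence on $S$. We must show that $u(0)\neq0$.

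Let $\lambda\to0$ along the positive axis, and put $b=b_1\in\Lambda_{5/6}$. By (3.3), for some $\epsilon>0$,
$$P=\lambda^{-1/6}\big(b+\log\lambda\cdot Nb+O(\lambda^\epsilon)\big).$$
Recall that $Nb$ is a nonzero vector of $J_{\mathbb C}$. Lemma 2.1 gives $(b|w_1)\ne0$, so
$$|(P|w_1)|^{-12}\asymp\lambda^{2}.$$

The coordinates $(\tau,z)$ of $P$ converge to $(\tau_0,z_0)$, where $\tau_0=(b|w_2)/(b|w_1)$ and $z_0$ is the $K$-component of $b/(b|w_1)$. By the same lemma, $\tau_0$ is not real.

If $\varphi_{30}(\tau_0,z_0)$ were zero, then $b$ would be orthogonal to a vector $r+mw_1+nw_2$, with $r$ a root of $K$ and $m,n\in\mathbb Z$. Such a vector is a root in $J^\perp$, so Lemma 2.1 excludes this.

Finally, (2.4) gives
$$\rho=\pm\frac25\cdot\frac{\log\lambda}{2\pi\mathbf i}+O(1).$$
The sign is determined by $\operatorname{Im}\rho>0$, and so $|e^{2\pi\mathbf i\rho}|\asymp\lambda^{2/5}$. Substituting in (4.1), we get
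$$|\Phi(P)|\asymp\lambda^{2}\cdot\lambda^{30\cdot2/5}=\lambda^{14}.$$
Comparison with (3.1) shows that $u(0)\ne0$. ∎

### 4.3 Proof of Theorem 1.1(d)

Let $R\subset\Lambda$ be the root system of the cycles vanishing at the singular points of $V_s$. Let $W$ be its Weyl group and $\mathfrak h$ its complex span.

By openness of versality and the description of the deformations of simple singularities [4, 16], the germ $(S,s)$ is the quotient by $W$ of a smooth germ $\widetilde S=(\mathfrak h\times\mathbb C^k,0)$. The discriminant is the image of the reflection hyperplanes, and the local monodromy acts through $W$.

Thus $P$ lifts to a single-valued $W$-equivariant function on the complement of these hyperplanes. By (3.2) and Hartogs' theorem, it extends holomorphically to $\widetilde S$. Its values remain in $\mathcal D^\bullet$.

At a general point of a reflection hyperplane, $\Delta^{1/2}$ is a coordinate. Proposition 3.3 shows that the Jacobian of $[P]\colon\widetilde S\to\mathcal D$ is nonzero there, as well as off the hyperplanes. Its zero set has codimension at least 2, so it is empty. Hence $[P]$ is an equivariant local isomorphism.

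By part (c), the zero set of $\Phi$ near $P(s)$ is the union of the hyperplanes $r^\perp$ with $r\in R$. Since $\Phi$ vanishes on the hyperplane of every root, the roots orthogonal to $P(s)$ are exactly those of $R$. In particular $W_s=W$. ∎

### 4.4 Proof of Theorem 1.2

For $s\in S_0$, the fiber $V_s$ is singular exactly when the corresponding deformation of the surface $\{g=0\}$ is singular. The function $\Delta_0$ is irreducible and has order 14 on the $\lambda$-axis. By (3.1), $\Delta|_{S_0}$ is a unit times $\Delta_0^2$. Taking a square root in Theorem 1.1(c) gives the stated formula.

On $S_0$ we have $P=P_1$ by Lemma 3.2. This vector lies in an eigenspace of the symmetry of order 3. The two eigenspaces are complex conjugate, so $(v|\bar v)$ has signature $(13,1)$ on each. The negative lines in such an eigenspace form the ball of $L$. The restriction of $[P]$ is an immersion between manifolds of dimension 13, hence a local isomorphism.

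It remains to identify $L$ and the monodromy group $\Gamma_0\subset\operatorname{Aut}(L)$. We use the following theorem of Basak [5] (see also Allcock [2]).

> Let $Y_{555}$ be the tree with one central vertex and three arms of five vertices each. Suppose that a non-degenerate Hermitian $\mathcal E$-lattice is spanned by 16 vectors of norm 3 indexed by $Y_{555}$. Suppose that their inner products have absolute value $\sqrt3$ for adjacent vertices and vanish for distinct non-adjacent vertices. Then it is the lattice of [1], and the complex reflections of order 3 in these vectors generate its isometry group.

A node of the surface gives a singularity of type $A_2$ on $V_s$. If $y\in H$ is the vanishing cycle of the node, then the vanishing lattice of this singularity is $\mathcal Ey$. Its monodromy is a complex reflection of order 3 in $y$. So $\Gamma_0$ contains the reflections in $a$ and in $e_{i1},\dots,e_{i4}$. Conjugating by $\sigma\in\Gamma_0$, we also get the reflection in
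$$e_{i0}=d-(e_{i1}+\dots+e_{i4}).$$

The reflections in $e_{i1},\dots,e_{i4}$ generate the Shephard–Todd group $G_{32}$. This group fixes $d$ and acts transitively on the 240 roots of $K_i$. Hence $\Gamma_0$ contains the reflection in $d+r$ for every root $r\in K_i$.

Put $\xi=\bar\kappa/\kappa$, which is a primitive 6th root of unity. Define
$$n_j=1+\xi+\dots+\xi^{j-1},\qquad r_i=\sum_{j=1}^4n_je_{ij}.$$
With $n_0=0$, we have $3n_j=\kappa n_{j+1}+\bar\kappa n_{j-1}$. Formula (2.2) therefore gives
$$\langle r_i,e_{ij}\rangle=0\quad(j=1,2,3),\qquad\langle r_i,e_{i4}\rangle=\kappa n_5,\qquad\langle r_i,a\rangle=-\kappa .$$
Since $|n_4|=\sqrt3$ and $|n_5|=1$, we get $\langle r_i,r_i\rangle=3$. Thus $r_i$ is a root of $K_i$.

The number $\nu=\kappa/(\varepsilon-\bar\varepsilon)$ is a unit of $\mathcal E$. The vector $r_i'=r_i+\nu d$ is orthogonal to $a$, and its reflection belongs to $\Gamma_0$.

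The vector $a$ and the three chains $e_{i1},e_{i2},e_{i3},e_{i4},r_i'$ span $L$ and have the inner products prescribed by $Y_{555}$. The quoted theorem identifies $L$ and shows that $\Gamma_0=\operatorname{Aut}(L)$. ∎

## References

[1] Allcock D., A monstrous proposal, in Groups and Symmetries, *CRM Proc. Lecture Notes*, Vol. 47, Amer. Math. Soc., Providence, RI, 2009, 17–24.

[2] Allcock D., On the $Y_{555}$ complex reflection group, *J. Algebra* **322** (2009), 1454–1465.

[3] Allcock D., Carlson J.A., Toledo D., The complex hyperbolic geometry of the moduli space of cubic surfaces, *J. Algebraic Geom.* **11** (2002), 659–724.

[4] Arnold V.I., Gusein-Zade S.M., Varchenko A.N., Singularities of differentiable maps, Vol. II, Birkhäuser, Boston, 1988.

[5] Basak T., The complex Lorentzian Leech lattice and the bimonster, *J. Algebra* **309** (2007), 32–56.

[6] Borcherds R.E., Automorphic forms on $O_{s+2,2}(\mathbb R)$ and infinite products, *Invent. Math.* **120** (1995), 161–213.

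[7] Borcherds R.E., Katzarkov L., Pantev T., Shepherd-Barron N.I., Families of K3 surfaces, *J. Algebraic Geom.* **7** (1998), 183–193.

[8] Ebeling W., An arithmetic characterisation of the symmetric monodromy groups of singularities, *Invent. Math.* **77** (1984), 85–99.

[9] Gabrielov A.M., Dynkin diagrams for unimodal singularities, *Funct. Anal. Appl.* **8** (1974), 192–196.

[10] Grauert H., Remmert R., Plurisubharmonische Funktionen in komplexen Räumen, *Math. Z.* **65** (1956), 175–194.

[11] Griffiths P.A., Periods of integrals on algebraic manifolds. III, *Publ. Math. Inst. Hautes Études Sci.* **38** (1970), 125–180.

[12] Gritsenko V.A., Nikulin V.V., K3 surfaces, Lorentzian Kac–Moody algebras and mirror symmetry, *Math. Res. Lett.* **3** (1996), 211–229.

[13] Gritsenko V.A., Reflective modular forms and applications, *Russian Math. Surveys* **73** (2018), 797–864; see also 24 faces of the Borcherds modular form $\Phi_{12}$, arXiv:1203.6503.

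[14] Looijenga E., On the semi-universal deformation of a simple-elliptic hypersurface singularity. II. The discriminant, *Topology* **17** (1978), 23–40.

[15] Looijenga E., Rational surfaces with an anti-canonical cycle, *Ann. of Math.* **114** (1981), 267–322.

[16] Looijenga E., Isolated singular points on complete intersections, *London Math. Soc. Lecture Note Ser.*, Vol. 77, Cambridge University Press, 1984.

[17] Milanov T., Zha C., Integral structure for simple singularities, *SIGMA* **16** (2020), 081, arXiv:2003.12820.

[18] Saito K., Primitive automorphic forms, in Mathematics Unlimited – 2001 and Beyond, Springer, Berlin, 2001, 1003–1018.

[19] Saito M., Exponents and Newton polyhedra of isolated hypersurface singularities, *Math. Ann.* **281** (1988), 411–417.

[20] Scherk J., Steenbrink J.H.M., On the mixed Hodge structure on the cohomology of the Milnor fibre, *Math. Ann.* **271** (1985), 641–665.

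[21] Schmid W., Variation of Hodge structure: the singularities of the period mapping, *Invent. Math.* **22** (1973), 211–319.

[22] Steenbrink J.H.M., Intersection form for quasi-homogeneous singularities, *Compositio Math.* **34** (1977), 211–223.
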